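\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ot}{\otimes}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Avg}{\operatorname{Avg}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}

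\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\title[Nichols algebras and $5$-torsion in class groups]{Nichols algebras and the average $5$-torsion in class groups of quadratic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime power $q$ prime to $10$, we prove that the $5$-torsion of the class group of an imaginary quadratic extension of $\F_q(t)$ has average size $2$, as predicted by Cohen and Lenstra. We also compute the moment attached to any abelian $\ell$-group $H$ of odd order when $q>|H|^2$. The proofs use orders and degenerations of braided vector spaces to bound the homology of Nichols algebras and quantum shuffle algebras.
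\end{abstract}

\maketitle

\section{Introduction}

Class groups of quadratic fields have been studied since Gauss. The heuristics of Cohen and Lenstra \cite{CL} predict how their odd parts are distributed, over $\Q$ as well as over $\F_q(t)$. The prediction is usually tested on moments, the simplest being the average size of the $\ell$-torsion. A recent survey is \cite{El}.

Throughout, $q$ is an odd prime power, $\ell\nmid q$ is an odd prime, and $H$ is a finite abelian $\ell$-group. Let $\cP_n$ be the set of monic squarefree $f\in\F_q[t]$ of degree $n$, and let $\Cl_f$ be the class group of $\F_q[t,\sqrt f]$. We write $\Avg$ for the limit of the averages over $\cP_n$ as $n\to\infty$ through \emph{odd} integers, with $q$ fixed. Including the correction for roots of unity \cite{LST}, the conjecture reads
\begin{equation}\label{eq:CL}
\Avg|\Sur(\Cl_f,H)|=|(\wedge^2H)[q-1]|.
\end{equation}

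For $H=\Z/3$ this is due to Datskovsky and Wright \cite{DW}, following Davenport and Heilbronn \cite{DH}. For general $H$, Ellenberg, Venkatesh and Westerland \cite{EVW} proved a version with an additional limit $q\to\infty$. Landesman and Levy \cite{LL} then proved \eqref{eq:CL} for $q$ larger than a constant depending on $H$. Secondary terms were studied by Ma \cite{Ma2}, again for large $q$. As far as we know, $\Z/3$ has been the only non-trivial group for which \eqref{eq:CL} was known for every $q$.

Nichols algebras entered the subject with the work of Ellenberg, Tran and Westerland \cite{ETW} and of Kapranov and Schechtman \cite{KS}; see also \cite{Ma1}. Let $G=H\rtimes\{\pm1\}$, let $X$ be its class of involutions, and let $V_H=\Q X$ with the braiding
\[ c(x\ot y)=-xyx^{-1}\ot x,\qquad x,y\in X. \]
We measure the Nichols algebra $\NA(V_H)$ by
\[ \rho(H)=\max\Big\{1,\ \limsup_{n\to\infty}\big(\dim\NA^n(V_H)\big)^{1/n}\Big\}\le|H|. \]

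\begin{exa}
If $H=\Z/3$, then $\dim\NA(V_H)=12$. Chang \cite{Ch} showed that the cohomology of this algebra counts cubic rings. He suggested that in general the complexity of a Nichols algebra reflects that of the associated counting problem.
\end{exa}

\begin{exa}
If $H=\Z/\ell$ with $\ell\ge5$, then $\dim\NA(V_H)=\infty$ by a theorem of Heckenberger, Meir and Vendramin \cite{HMV}. They reduce an order of $V_H$ modulo $\ell$ and filter it by the powers of the augmentation ideal of $H$. The resulting degeneration is governed by a braiding of diagonal type.
\end{exa}

In \cite{HMV} this degeneration bounds dimensions from below. Here we use it to bound homology from above, and this settles the first open case of \eqref{eq:CL} over all admissible finite fields.

\begin{thm}\label{thm:five}
Assume that $\gcd(q,10)=1$. Then $\Avg|\Cl_f[5]|=2$.
\end{thm}

For arbitrary $H$ we obtain a quadratic threshold.

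\begin{thm}\label{thm:all}
Assume that $q>|H|^2$. Then \eqref{eq:CL} holds, and the averages over $\cP_n$ converge exponentially fast.
\end{thm}

Theorem~\ref{thm:five} follows from the next result, since we prove that $\rho(\Z/5)=1$.

\begin{thm}\label{thm:rho}
Let $H=(\Z/\ell)^k$ with $k\ge1$, and assume that $q>\rho(H)^2$. Then
\[ \Avg|\Cl_f[\ell]|^k=\sum_{j=0}^k\binom kj_{\!\ell}\gcd(\ell,q-1)^{j(j-1)/2}. \]
\end{thm}

Here $\binom kj_\ell$ is a Gaussian binomial coefficient. We also prove that $\rho((\Z/3)^2)=1$, which gives the third row of Table~\ref{tab}. We make no claim about even degrees or number fields.

\begin{table}[ht]
\caption{Values of $q$, prime to $2\ell$, for which \eqref{eq:CL} holds.}\label{tab}
\begin{tabular}{|c|c|c|}
\hline
$H$ & Earlier work & This paper\\ \hline
$\Z/3$ & all $q$ \cite{DW} & \\ \hline
$\Z/5$ & large $q$ \cite{LL} & all $q$\\ \hline
$(\Z/3)^2$ & large $q$ \cite{LL} & all $q$\\ \hline
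any abelian $\ell$-group & large $q$ \cite{LL} & $q>|H|^2$\\ \hline
\end{tabular}
\end{table}

Section~\ref{s:pre} collects facts on Hurwitz spaces. Section~\ref{s:orders} contains the degeneration argument, and Section~\ref{s:growth} the growth estimates. In Section~\ref{s:virtual} we prepare a sieve. The theorems are proved in Section~\ref{s:proof} and illustrated in Section~\ref{s:example}. An appendix treats Hurwitz spaces of the punctured plane.

\subsection*{The strategy of the proof}
We first degenerate the quantum shuffle algebra and the Nichols algebra of $V_H$ to truncated skew polynomial rings in characteristic $\ell$. Together with \cite{LL}, the bound for the shuffle algebra gives Theorem~\ref{thm:all}. For smaller $q$ we extend the counting function to all monic polynomials by intersection cohomology, as is done for multiple Dirichlet series in \cite{Sa}. The Betti numbers are then controlled by the Nichols algebra, which for $\Z/5$ we bound by a quantum affine algebra. Next we subtract the point counts of certain torsors, whose averages are known by Weil's theorem, so that all large Frobenius eigenvalues cancel. A sieve in the spirit of \cite{DH} leads back to squarefree polynomials.

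\section{Preliminaries}\label{s:pre}

The quantum shuffle algebra $\cA(V)$ of a braided vector space is $\bigoplus_nV^{\ot n}$ with the braided shuffle product and the deconcatenation coproduct. The Nichols algebra $\NA(V)$ is the subalgebra generated by $V$. It is a subcoalgebra, and $\NA^n(V)$ is the image of the symmetrizer $S_n\in\Z B_n$, where $B_n$ is the braid group. See \cite{HS}.

We identify $\Sym^n\A^1$ with the space of monic polynomials of degree $n$, and $\Conf_n\A^1$ with the squarefree ones. Intermediate extensions $\IC(\cM)$ are normalized so that $\cM$ lies in degree $0$.

A \emph{crossed set} is a finite right $G$-set $Y$ with a map $y\mapsto|y|\in G$ such that $|y^g|=g^{-1}|y|g$. Examples are $X$, $H$ and products of crossed sets. The rule $(y,z)\mapsto(z,y^{|z|})$ is a braiding. Let $\Sigma\subset\C$ consist of $m$ points, carrying crossed sets $Y_1,\dots,Y_m$. Then $\pi_1\Conf_n(\C\setminus\Sigma)$ acts on $X^n\times\prod_jY_j$. We call the permutation representation $\cM_n$ a \emph{Hurwitz system}, and denote it by $\cL_n$ if $\Sigma=\emptyset$.

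\begin{thm}[{\cite{ETW}, \cite[\S3.3]{KS}}]\label{thm:KS}
For all $n$ and $i$,
\begin{align*}
\dim H_i(\Conf_n\C,\cL_n)&=\dim\Tor^{\cA(V_H)}_{n-i,n}(\Q,\Q),\\
\dim H^i(\Sym^n\C,\IC(\cL_n))&=\dim\Tor^{\NA(V_H)}_{n-i,n}(\Q,\Q).
\end{align*}
\end{thm}

By duality, the second number is also the dimension of $H_c^{2n-i}$. By scaling, it is the dimension of the stalk of $\cH^i\IC(\cL_n)$ at $t^n$.

\begin{thm}\label{thm:LL}
There is $I\ge1$, depending only on $H$, such that the following hold for $n\ge I(i+1)$.
\begin{enumerate}
\item \cite[Theorem 6.1]{EVW} For a suitable $N\ge1$ depending only on $H$, the sum $U$ over $x\in X$ of the operators adding $N$ points labelled $x$ maps $H_i(\Conf_n\C,\cL_n)$ isomorphically onto $H_i(\Conf_{n+N}\C,\cL_{n+N})$.
\item \cite[\S1.3]{LL} $H_i(\Conf_n\C,\sigma)=0$ for each non-trivial irreducible constituent $\sigma$ of $\cL_n$.
\end{enumerate}
\end{thm}

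The following variant is deduced from it in the appendix.

\begin{pro}\label{pro:stable}
There is $I\ge1$, depending only on $H$, such that $H_i(\Conf_n(\C\setminus\Sigma),\sigma)=0$ whenever $n\ge I(i+1)$ and $\sigma$ is a non-trivial irreducible constituent of a Hurwitz system.
\end{pro}

Over $\F_q$ we use sheaves with coefficients in $\overline\Q_\ell\cong\C$ and write $F$ for Frobenius. If $\cM$ has finite arithmetic monodromy, then $\cH^j\IC(\cM)$ has weights $\le j$, and $H^a_c$ raises weights by at most $a$; see \cite[\S5]{BBD}.

We pass between $\overline\F_q$ and $\C$ in the usual way. Lift a finite set $\Sigma\subset\overline\F_q$ to the Witt ring, and embed that ring in $\C$. All our covers of $\Conf_n(\A^1\setminus\Sigma)$ are defined over the Witt ring. After ordering the roots, the stratification by multiplicities comes from a hyperplane arrangement with the same combinatorics on both fibres. Stable marked rational curves compactify all strata with relative normal crossings, and the covers are tame by Abhyankar's lemma. Hence the direct images and truncations defining $\IC$ commute with base change and are lisse on the strata; see \cite[XIII]{SGA} and compare \cite[\S7]{EVW}. Taking invariants under the symmetric group, we may compute Betti numbers, stalks and geometric monodromy along strata over $\C$.

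\section{Orders and degenerations of shuffle algebras}\label{s:orders}

The lattice $\Z X$ is an order of $V_H$ in the sense of \cite{HMV}. Let $\bar V=\F_\ell X$ be its reduction. The filtration of \cite[\S4]{HMV} makes its braiding triangular.

\begin{lem}\label{lem:tri}
There are a totally ordered basis of $\bar V$ and signs $\chi(b)$ such that
\[ c(a\ot b)\in\chi(b)\,b\ot a+\bar V_{<b}\ot\bar V \]
for all $a\in\bar V$ and all basis vectors $b$. Here $\bar V_{<b}$ is spanned by the smaller basis vectors.
\end{lem}

\begin{proof}
The ideal $J\subset\F_\ell G$ generated by all $h-1$ with $h\in H$ is nilpotent. On $J^i\bar V/J^{i+1}\bar V$ all elements of $X$ act by the same involution. Lift eigenbases of these quotients, and order them so that vectors with larger $i$ are smaller. The formula then holds for $a\in X$, hence for all $a$.
\end{proof}

The next argument adapts the PBW theorems of Kharchenko \cite{Kh} and Ufer \cite{Uf} to algebras which need not be generated in degree one.

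\begin{pro}\label{pro:gr}
Let $\bar D$ be a graded subalgebra and subcoalgebra of $\cA(\bar V)$. Then $\bar D$ has an algebra filtration such that $\gr\bar D$ is presented by homogeneous generators $y$ and relations
\[ y^{N_y}=0,\qquad yy'=\pm y'y\quad(y\ne y'),\qquad N_y\in\{2,\ell\}. \]
\end{pro}

\begin{proof}
Order the words of each length in the basis of Lemma~\ref{lem:tri} lexicographically. Each word is uniquely a non-increasing concatenation $\prod_ll^{m_l}$ of Lyndon words. For $u=\prod l^{m_l}$ and $v=\prod l^{n_l}$ put $u*v=\prod l^{m_l+n_l}$. By Radford's theorem \cite[Theorem 6.1]{Re}, the ordinary shuffle product of the Lyndon factors of $u$, divided by $\prod m_l!$, is $u$ plus a non-negative combination of smaller words. Therefore $u*v$ is the largest shuffle of $u$ and $v$, and it arises only from the $\prod\binom{m_l+n_l}{m_l}$ shuffles that sort whole factors. If $u<u'$, applying one such shuffle to $(u',v)$ shows that $u*v<u'*v$.

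Compute a braided shuffle of $u$ and $v$ by moving the letters of $v$ to the left, starting with the first. By Lemma~\ref{lem:tri}, in each resulting term a letter either arrives unchanged and has changed nothing on its way, or arrives as a smaller letter. Nothing to the left of its destination is affected. So we get the ordinary shuffle with a sign, plus smaller words. It follows that
\begin{equation}\label{eq:lead}
u\cdot v=\prod_{l<l'}\chi(l,l')^{m_ln_{l'}}\prod_l\binom{m_l+n_l}{m_l}_{\!\chi(l,l)}\,u*v+\text{smaller words},
\end{equation}
where $\chi(l,l')=\pm1$ is the sign for moving $l'$ past $l$. Thus the ordered monoid of words filters $\bar D$, and $\gr\bar D$ has as basis the set $\mathcal W$ of leading words of elements of $\bar D$.

If $uv$ is the leading word of $z\in\bar D$, then $u$ is the leading word of $(\mathrm{id}\ot v^*)\Delta(z)\in\bar D$, and similarly for $v$. So $\mathcal W$ is closed under factors. Together with \eqref{eq:lead}, this shows that $\prod l^{m_l}\in\mathcal W$ if and only if $l^{m_l}\in\mathcal W$ for all $l$. Hence $\gr\bar D$ is a tensor product, twisted by signs, of the subalgebras $D_l$ spanned by the words $l^m\in\mathcal W$.

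By the theorem of Lucas, the span of all $l^m$ in $\gr\cA(\bar V)$ is a truncated polynomial ring. Its generators have $m=1,\ell,\ell^2,\dots$ if $\chi(l,l)=1$, and $m=1,2,2\ell,2\ell^2,\dots$ otherwise. The nilpotency orders are the ratios of consecutive terms. As $D_l$ is a subalgebra spanned by an initial segment of the $l^m$, it is generated by an initial segment of these generators.
\end{proof}

\begin{thm}\label{thm:tor}
Let $D$ be $\cA(V_H)$ or $\NA(V_H)$, and let $0<s<1$ satisfy $\sum_ns^n\dim D^n<\infty$. Then there is $C$ such that for all $n$,
\[ \sum_is^i\dim\Tor^D_{n-i,n}(\Q,\Q)\le C(n+1)^{|H|}. \]
\end{thm}

\begin{proof}
The order $D\cap\cA(\Z X)$ is a direct summand of $\cA(\Z X)$ as an abelian group. Its reduction $\bar D$ is therefore a subalgebra and subcoalgebra of $\cA(\bar V)$ with the same Hilbert series as $D$. The bar complex has finite rank in each degree $n$, so the dimensions of the Tor groups can only increase when we pass from $D$ to $\bar D$ and then to $\gr\bar D$. Over $\gr\bar D$, the trivial module is resolved by the twisted tensor product of the periodic resolutions for the rings $\F_\ell[y]/(y^{N_y})$; see \cite[\S4]{MPSW}. With $d_y=\deg y$ we obtain, coefficientwise,
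\[ \sum_{n,i}t^ns^i\dim\Tor^D_{n-i,n}\le\prod_y\frac{1+t^{d_y}s^{d_y-1}}{1-t^{N_yd_y}s^{N_yd_y-2}}. \]
There are at most $\dim D^d$ generators of degree $d$. Hence the factors with $d_y\ge2$ have a product which is bounded for $0\le t\le1$. There are at most $|H|$ other factors, each at most $2/(1-t)$. Now take $t=1-1/(n+2)$.
\end{proof}

\begin{cor}\label{cor:betti}
Let $0<s<1/\rho(H)$. There is $C$ such that every Hurwitz system with $m$ punctures and $|Y_j|\le|H|$ satisfies
\[ \sum_is^i\dim H_c^{2n-i}\big(\Sym^n(\C\setminus\Sigma),\IC(\cM_n)\big)\le C^{m+1}(n+1)^{|H|}. \]
\end{cor}

\begin{proof}
Join the punctures to infinity by disjoint open rays $R_1,\dots,R_m$. The rest of $\C\setminus\Sigma$ is an open disc $\Delta$, and $\Sym^n(\C\setminus\Sigma)$ is stratified by the pieces $\Sym^{n_0}\Delta\times\prod_j\Sym^{n_j}R_j$. Choose disjoint open sectors $\Delta_j$ around the rays. A neighbourhood of a piece consists of the divisors which have, for each $j$, a group of $n_j$ points in $\Delta_j$ closer in angle to the rays than the remaining $n_0$ points. This neighbourhood is also open in $\Sym^{n_0}\Delta\times\prod_j\Sym^{n_j}\Delta_j$. Its squarefree part has fundamental group $\prod_{j\ge0}B_{n_j}$, and there $\cM_n$ is a sum of $\prod|Y_j|$ copies of $\boxtimes_j\cL_{n_j}$. So on the piece, $\IC(\cM_n)$ is the corresponding sum of external products.

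We claim that $H_c^*(\Sym^n\R,\IC(\cL_n))$ lies in degree $n$ and has dimension $\dim\NA^n(V_H)$. The first assertion is the purity of hyperbolic stalks \cite[\S2]{KSreal}, applied on $\C^n$. For the second, let $e(t)$ and $r(t)$ be the generating series of the compactly supported Euler characteristics for $\C$ and $\R$. Cutting $\C$ along $\R$ as above gives $e=e^2r$. By Theorem~\ref{thm:KS}, $1/e(t)=\sum_n(-t)^n\dim\NA^n(V_H)$, which proves the claim.

Thus each ray contributes a factor of at most $|H|\sum_ns^n\dim\NA^n(V_H)<\infty$. The disc is covered by Theorems~\ref{thm:KS} and~\ref{thm:tor}.
\end{proof}

\section{Two Nichols algebras of subexponential growth}\label{s:growth}

\begin{lem}\label{lem:rank}
Let $L$ be a finite-dimensional complex braided vector space. Let $K\in\mathrm{GL}(L)$ have eigenvalues of modulus one, with $K\ot K$ commuting with the braiding. Assume that
\begin{equation}\label{eq:trace}
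\tr(\beta\mid V_H^{\ot n})=\tr(K^{\ot n}\beta\mid L^{\ot n})\qquad\text{for all }\beta\in B_n.
\end{equation}
Then $\dim\NA^n(V_H)\le\dim\NA^n(L)$.
\end{lem}

\begin{proof}
The group $B_n$ acts on $V_H^{\ot n}$ through a finite quotient. By semisimplicity there is $b\in\C B_n$ such that $S_nb$ acts there as an idempotent of the same rank as $S_n$. Choose a polynomial $p$ with $p(0)=0$ and $p(1)=1$ such that $p(S_nb)$ is idempotent on $L^{\ot n}$. By \eqref{eq:trace}, $\dim\NA^n(V_H)$ is the trace of $K^{\ot n}$ on the image of this idempotent. That image is contained in $\NA^n(L)$.
\end{proof}

\begin{thm}\label{thm:growth}
Let $H$ be $\Z/5$ or $(\Z/3)^2$. Then $\dim\NA^n(V_H)\le e^{C\sqrt n}$ for some $C$. In particular, $\rho(H)=1$.
\end{thm}

\begin{proof}
Let $\beta\in B_n$ have exponent sum $e$ and closure $\hat\beta$. Let $d$ be the dimension of the first homology over $\F_\ell$ of the double cover of $S^3$ branched along $\hat\beta$. The fixed points of $\beta$ in $X^n$ are the Fox colourings of $\hat\beta$, so
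\[ \tr(\beta\mid V_H^{\ot n})=(-1)^e|H|^{d+1}. \]
We use quantum groups $U_v(\mathfrak g)$ whose short roots have square length $2$. A simple module of highest weight $\lambda$ is braided by the $R$-matrix, which acts on the square of the highest weight vector by $v^{(\lambda,\lambda)}$. Let $K$ be the group-like element defining the quantum trace. We use the identification of quantum traces with link polynomials from \cite{Tu}.

Let $H=\Z/5$ and $v=e^{\pi i/10}$. The four-dimensional module of $U_v(\mathfrak{sp}_4)$ has twist $v^5=i$ and quantum dimension $v^4+v^2+v^{-2}+v^{-4}=\sqrt5$. Moreover, $v-v^{-1}=2i\cos(2\pi/5)$. The quantum trace of $\beta$ is therefore $\pm i^e\sqrt5$ times the Kauffman polynomial of $\hat\beta$ at $(1,2\cos(2\pi/5))$. By Jones \cite{Jo}, this value of the Kauffman polynomial is $\pm\sqrt5^{\,d}$. Squaring gives \eqref{eq:trace} for $\mathfrak g=\mathfrak{sp}_4\oplus\mathfrak{sp}_4$ and $L=\C^4\ot\C^4$.

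Let $H=(\Z/3)^2$ and $v=e^{\pi i/6}$. For the two-dimensional module of $U_v(\mathfrak{sl}_2)$, the quantum trace is $\pm(e^{\pi i/4})^e\sqrt3$ times the Jones polynomial at $e^{\pm\pi i/3}$. By Lickorish and Millett \cite{LM}, this value is $\sqrt3^{\,d}$ times a power of $i$. Taking fourth powers gives \eqref{eq:trace} for $\mathfrak g=\mathfrak{sl}_2^{\oplus4}$ and $L=(\C^2)^{\ot4}$.

In both cases $L$ is a specialization of an order over $\C[v^{\pm1}]$ of the generic module $L_v$. The rank of $S_n$ cannot increase under specialization, so Lemma~\ref{lem:rank} gives $\dim\NA^n(V_H)\le\dim\NA^n(L_v)$.

Let $\alpha_1,\dots,\alpha_4$ be the simple roots of $\mathfrak g$, and let $\alpha_0=-\lambda$ be the lowest weight of $L$. By Rosso's inductive construction \cite{Ro}, see also \cite[\S13.2]{HS}, the Nichols algebra of diagonal type with matrix $(v^{(\alpha_i,\alpha_j)})_{0\le i,j\le4}$ is isomorphic to $\NA(L_v)\ot U_v^+(\mathfrak g)$ as a graded space. In both cases $(\alpha_0,\alpha_0)=2$, and $(\alpha_0,\alpha_i)$ is $-1$ for short and $0$ for long $\alpha_i$. So the Cartan matrix is of affine type $C_4^{(1)}$ or $D_4^{(1)}$, respectively. By \cite[Theorem 33.1.3]{Lu}, the Hilbert series of $\NA(L_v)$ is $\prod_{n\ge1}(1-t^n)^{-d_n}$, where $d_n$ counts, with multiplicity, the roots in which $\alpha_0$ has coefficient $n$. In an affine root system the numbers $d_n$ are bounded. The claim follows from the standard bound for the partition function.
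\end{proof}

\section{A virtual local system}\label{s:virtual}

In this section $H=(\Z/\ell)^k$ and $n$ is odd. Constants depend only on $q$, $\ell$ and $k$. Let $C_f$ be the complete curve $y^2=f(t)$, with one smooth point $\infty$ at infinity. For squarefree $f$ let $J_f$ be its Jacobian. Then $\Cl_f=J_f(\F_q)$, and we put $a(f)=|\Cl_f[\ell]|$ and $E=J_f[\ell]$.

\subsection{Auxiliary torsors}
Fix $x_1,\dots,x_k\in\overline\F_q$ of distinct degrees $d_1,\dots,d_k$, all divisible by $\ell-1$, with minimal polynomials $P_1,\dots,P_k$. Let $f\in\cP_n$ be prime to $P=P_1\cdots P_k$. Remove from $C_f$ the points over the roots of $P$, and let $\Lambda$ be the part of the first geometric homology over $\F_\ell$ on which the hyperelliptic involution acts by $-1$. It has an alternating form with values in $\mu_\ell$. The radical has a basis of classes $u_z$, one for each root $z$ of $P$, given by the difference of the loops around the two points over $z$. The quotient by the radical is $E$.

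Let $N$ be $\F_\ell$ or $\mu_\ell$. An element of $\Hom(\Lambda,N)$ has a residue in $N(-1)$ at each removed point, and conjugate points have opposite residues. Fix $0\ne\eta\in N(-1)$; it is fixed by each $F^{d_i}$. Let $\cT_i(N)\subset\Hom(\Lambda,N)$ be the set of elements with residues $\pm F^b\eta$ over $F^bx_i$ for all $b$, and with all other residues zero. Define the Galois sets
\[ \cT^{(j)}=\mu_\ell^{\,j(j-1)/2}\times\prod_{i\le j}\cT_i(\mu_\ell)\times\prod_{i>j}\cT_i(\F_\ell), \]
where the first factor is a Cartesian power, and the virtual permutation representation
\[ \Theta=[E^k]-\sum_{j=0}^k\binom kj_{\!\ell}[\cT^{(j)}]. \]

\begin{lem}\label{lem:weil}
Fix $f\in\cP_n$ and $N$. Let $t(x_i)=|\cT_i(N)^F|$ if $P_i\nmid f$, and $t(x_i)=0$ otherwise. The mean of $t(x_i)$ over all $x_i$ of degree $d=d_i$ is $1+O(a(f)\,n\,q^{-d/2})$.
\end{lem}

\begin{proof}
The elements with given residues form a torsor under $M=\Hom(E,N)$, and $|M^F|=a(f)$. The admissible $F$-invariant systems of residues correspond to the points $p\in C_f(\F_{q^d})$ over $x_i$, where $p$ is the point with residue $\eta$. The class of the torsor in $H^1(\F_q,M)$ is $\pm\lambda(p-\bar p)$, where
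\[ \lambda\colon J_f(\F_{q^d})\to H^1(\F_{q^d},E)\xrightarrow{\ \eta\ }H^1(\F_{q^d},M)\to H^1(\F_q,M) \]
starts with the Kummer map and ends with corestriction. All three maps are onto. Since $p-\bar p\sim2(p-\infty)$, the torsor has $\sum_\psi\psi(2\lambda(p-\infty))$ fixed points, where $\psi$ runs over the $a(f)$ characters of $H^1(\F_q,M)$.

Sum over all $p\in C_f(\F_{q^d})$. By Weil's theorem, $\psi=1$ contributes $q^d+O(nq^{d/2})$ and each other character contributes $O(nq^{d/2})$. Only $O(n+q^{d/2})$ points are ramified or lie over elements of smaller degree.
\end{proof}

\subsection{Monodromy near a stratum}
Let $R\in\F_q[t]$ be monic, squarefree and prime to $P$, and let $h$ be a monic divisor of $R$. Let $\Sigma$ be the set of roots of $RP$, and put
\[ \nu=n-\deg h,\qquad \cS=\Sym^\nu(\A^1\setminus\Sigma). \]
Taking $f=hg$, we regard $\Lambda$ and $\Theta$ as objects on the squarefree locus of $\cS$. Let $\theta(g)$ be the trace of Frobenius on $\IC(\Theta)$ at $g\in\cS(\F_q)$.

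Over $\C$, the set $\Hom(\Lambda,H)$ is the set of tuples in $X^n\times H^{\deg P}$ modulo conjugation by $H$. As $n$ is odd, it is also the set of tuples with a prescribed product in $X$. Hence each term of $\Theta$ is geometrically a sum of a bounded number of summands of a Hurwitz system with $|Y_j|\le|H|$.

Let $g\in\cS(\C)$ have multiple roots $x$ of multiplicities $m_x\ge2$. Choose disjoint small discs around these roots and around the points of $\Sigma$, and let $\Omega$ be their complement. Consider the squarefree polynomials with $m_x$ roots in the disc at $x$ and all other roots in $\Omega$. Their fundamental group is the product of a braid group of $\Omega$ and the groups $B_{m_x}$. Let $\Gamma_0$ and $\Pi_x$ be the images of these factors in $\mathrm{GL}(\Lambda)$, and let $\Pi$ be generated by the $\Pi_x$.

An arc between two branch points lifts to a cycle $\delta\in\Lambda$. The half twist along it acts by the transvection $T_\delta(v)=v+\langle v,\delta\rangle\delta$ or its inverse. The space $\Phi_x=[\Pi_x,\Lambda]$ is spanned by a chain of $m_x-1$ such cycles. A chain through all $n$ branch points gives a basis of $E$, so $\Phi=\bigoplus_x\Phi_x$ embeds in $E$. Let $\Gamma$ be the group of all isometries of $\Lambda$ that fix $\Phi$ pointwise and send each $u_z$ to $\pm u_z$.

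\begin{lem}\label{lem:mon}
Assume that $g$ has at least $2k+6$ simple roots.
\begin{enumerate}
\item $\Gamma\subseteq\Gamma_0$.
\item Let $D\supseteq\Gamma$ be a subgroup of the arithmetic monodromy group of $\Lambda$ that preserves $\Phi$. Then $D$ normalizes $\Gamma$, and $\Theta^\Gamma=0$ as a virtual representation of $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The region $\Omega$ retracts onto a graph whose vertices are the simple roots. Its edges form a chain through these roots, together with one more arc from the first root to the second for each hole. The cycles over the edges span the anti-invariant homology of the preimage of $\Omega$. By excision and duality, its image in $\Lambda$ is $W=\Phi^\perp$.

We show that $T_w\in\Gamma_0$ for all $w\in W$, by an argument familiar from the theory of vanishing lattices. Let $W_0$ be spanned by the longest initial part of the chain with an even number of edges. It is non-degenerate of dimension at least $2k+4$, and $\Gamma_0\supseteq\Sp(W_0)$ by \cite{AC}. Write $W=W_0\perp W_1$. Let $W_2$ be the set of $u\in W_1$ such that $T_{a+u}\in\Gamma_0$ for one, hence for all, non-zero $a\in W_0$. Given $u,u'\in W_2$, choose independent $a,b\in W_0$ with $\langle b+u',a+u\rangle=1$. Then $T_{a+u}(b+u')=a+b+u+u'$, so $u+u'\in W_2$. Every edge cycle has a non-zero component in $W_0$, and therefore $W_2=W_1$. Finally, $T_u^2=T_{a+u}T_{a-u}T_a^{-2}$ for $u\in W_1$, and $T_u$ has odd order.

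Next, the $T_w$ generate the pointwise stabilizer of $\Phi$ in $\Sp(E)$. Indeed, let $\gamma$ lie in this stabilizer. If $\langle\gamma v,v\rangle\ne0$ for some $v$, then multiplying $\gamma$ by a power of the transvection along $\gamma v-v\in\Phi^\perp$ enlarges its fixed space. Otherwise polarization gives $\gamma^2=1$. Then $\gamma$ lies in the symplectic group of a non-degenerate subspace of $\Phi^\perp$, which is generated by transvections.

Now let $\gamma\in\Gamma$. Moving a simple root around $z$ gives an element of $\Gamma\cap\Gamma_0$ that changes the sign of $u_z$ and of no other $u_{z'}$. So we may assume that $\gamma$ is trivial on the radical and, by the last paragraph, on $E$. Then $\gamma$ is a product of maps
\begin{equation}\label{eq:transl}
T_w^{-1}T_{w+u_z}\colon v\mapsto v+\langle v,w\rangle u_z,\qquad w\in W,
\end{equation}
and these lie in $\Gamma_0$.

(2) The group $D$ acts by similitudes and permutes the lines $\F_\ell u_z$, so it normalizes $\Gamma$. We compare sets of $\Gamma$-orbits. To $(v_i)\in E^k$ attach the subspace $\{a\in\F_\ell^k:\sum a_iv_i\in\Phi\}$, say of codimension $j$. After a change of basis depending only on this subspace, $v_1,\dots,v_j$ are independent modulo $\Phi$ and the other $v_i$ lie in $\Phi$. By Witt's theorem, the orbit is determined by the latter vectors and by the pairings of $v_1,\dots,v_j$ with $\Phi$ and with each other. All values occur, because $\dim W_0\ge2k$. Hence, as $D$-sets,
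\[ E^k/\Gamma=\coprod_j\ \binom kj_{\!\ell}\text{ copies of }\ \mu_\ell^{\,j(j-1)/2}\times\Hom(\Phi,\mu_\ell)^j\times\Phi^{k-j}. \]
On $\cT^{(j)}$, the group $\Gamma$ is transitive on the possible residues. The maps \eqref{eq:transl} translate each factor $\cT_i$ separately by any form on $E$ that vanishes on $\Phi$. So restriction to $\Phi$ gives
\[ \cT^{(j)}/\Gamma=\mu_\ell^{\,j(j-1)/2}\times\Hom(\Phi,\mu_\ell)^j\times\Hom(\Phi,\F_\ell)^{k-j}. \]
An automorphism has equally many fixed points on $\Phi$ and on its dual. Thus the character of $\Theta^\Gamma$ vanishes.
\end{proof}

\subsection{Estimates for the trace function}

\begin{pro}\label{pro:sum}
Assume that $q>\rho(H)^2$. There are $C,\delta>0$ such that for $\nu\ge C$,
\[ \Big|\sum_{g\in\cS(\F_q)}\theta(g)\Big|\le C^{|\Sigma|+1}q^\nu e^{-\delta\nu}. \]
\end{pro}

\begin{proof}
Put $\varepsilon=1/(2I)$, with $I$ from Proposition~\ref{pro:stable}. We first show that all eigenvalues of weight $>(2-\varepsilon)\nu$ cancel in the virtual Frobenius module $\sum_a(-1)^aH_c^a(\cS_{\overline\F_q},\IC(\Theta))$.

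Stratify $\cS$ by multiplicities. Let $Z$ be a stratum with $m$ multiple roots of total multiplicity $e$. Up to a universal homeomorphism, remembering only the multiple roots is a fibration $p\colon Z\to B$ with $\dim B=m$. Its fibres are configuration spaces of $\nu-e$ points in a punctured line. By the K\"unneth formula and the support condition for intersection complexes, the sheaves $\cH^j\IC$ vanish on $Z$ for $j>\sum_x(m_x-2)=e-2m$. Hence
\[ H_c^*\big(B_{\overline\F_q},R^{2(\nu-e)-i}p_!\cH^j\IC\big) \]
has weights at most $2m+2(\nu-e)-i+e-2m=2\nu-e-i$. It remains to treat the terms with $e+i<\varepsilon\nu$. For large $\nu$ they satisfy $\nu-e\ge\max\{I(i+1),2k+6\}$.

Let $\mathcal G$ be the arithmetic monodromy group of $\Lambda$, and let $\pi\colon\tilde\cS\to\cS$ be the normalization in the corresponding Galois cover. Then $\IC(\sigma)=(\pi_*\IC_{\tilde\cS}\ot\sigma)^{\mathcal G}$ for each representation $\sigma$ of $\mathcal G$. Let $Z'$ be a connected component of $\pi^{-1}(Z)$, with stabilizer $D$. Then $\cH^j\IC(\sigma)|_Z=\Psi^j(\sigma|_D)$ for the additive functor
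\[ \Psi^j(\sigma)=\big(\pi_*(\cH^j\IC_{\tilde\cS}|_{Z'})\ot\sigma\big)^D \]
on representations of $D$. The group $D$ contains $\Gamma_0$ and normalizes the inertia group $\Pi$ of $Z'$. So it preserves $\Phi=[\Pi,\Lambda]$, and Lemma~\ref{lem:mon} applies.

For each term $\sigma$ of $\Theta$ write $\sigma|_D=\sigma^\Gamma\oplus\sigma'$. The contributions of the $\sigma^\Gamma$ cancel by Lemma~\ref{lem:mon}(2). A geometric fibre of $p$ has the product neighbourhood described before that lemma. On the fibre, therefore,
\[ \Psi^j(\sigma')=\bigoplus_\tau\cH^j\IC(\tau)_0\ot\Hom_\Pi(\tau,\sigma'), \]
where $\tau$ runs over the irreducible representations of $\Pi$ and the first factor is a constant stalk. Since $\Gamma\subseteq\Gamma_0$, this local system has no invariants. Its constituents occur in a Hurwitz system in which the multiple roots are additional punctures, carrying the crossed sets $X^{m_x}$. By Proposition~\ref{pro:stable} and Poincar\'e duality, $R^{2(\nu-e)-i}p_!\Psi^j(\sigma')=0$. This proves the cancellation.

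In the trace formula we may thus discard all eigenvalues of weight $>(2-\varepsilon)\nu$. Choose $s$ with $q^{-1/2}<s<1/\rho(H)$. A remaining eigenvalue on $H_c^{2\nu-i}$ has modulus at most
\[ q^{\nu-\max\{i,\varepsilon\nu\}/2}\le q^\nu s^i(s\sqrt q)^{-\varepsilon\nu}. \]
Now apply Corollary~\ref{cor:betti}.
\end{proof}

In the next lemma $Q$ denotes a monic irreducible polynomial and $|Q|=q^{\deg Q}$. It is important that the constant is not raised to the power $\deg Q$.

\begin{lem}\label{lem:tail}
There is $C$ with the following property. Let $g\in\cS(\F_q)$, and write $hg$ as a monic squarefree polynomial $f_0$ times a square. Then
\[ |\theta(g)|\le C\,a(f_0)^k\prod_{Q^m\|g,\ m\ge2}C^m|Q|^{(m-2)/2}. \]
\end{lem}

\begin{proof}
It suffices to bound the trace for $\cT=E^k\cong\Hom(E,\mu_\ell)^k$ and for $\cT=\prod_i\cT_i(N_i)$. In both cases $\cT\subseteq\Hom(\Lambda,N)$, where $N$ is a sum of $k$ modules $\F_\ell$ or $\mu_\ell$. Let $A_x\subseteq\Hom(E,N)$ be the subgroup given by pairing with $\Phi_x$. The sum $A=\bigoplus_xA_x$ is direct, $\cT$ is a union of cosets of $A$, and $\Pi_x$ acts trivially modulo $A_x$. So each coset $\xi$ is $\Pi$-stable and is canonically the product of the sets $\xi_x=\xi/\bigoplus_{x'\ne x}A_{x'}$. Only $\Pi_x$ acts on $\xi_x$, and $\xi_x$ is the $B_{m_x}$-set of tuples in $X^{m_x}$ with a given product. The K\"unneth formula gives a Frobenius-equivariant decomposition
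\[ \IC([\cT])_g=\bigoplus_\xi\bigotimes_x\IC([\xi_x])_x. \]

Only $F$-stable cosets contribute to the trace. For such a coset and $Q^m\|g$, Frobenius permutes cyclically the factors indexed by the roots of $Q$. Its trace on their product is, up to signs in each degree, the trace of $F^{\deg Q}$ on one factor. That factor has weights $\le m-2$. By Theorem~\ref{thm:KS} and the size of the bar complex, its dimension is at most $(2|H|)^m$. So a coset contributes at most $\prod(2|H|)^m|Q|^{(m-2)/2}$.

It remains to count stable cosets. There are at most $2^k$ invariant systems of residues. For each, the cosets form a torsor under $\Hom(E,N)/A=\Hom(E^\Pi,N)$. The vanishing cycle sequence identifies $E^\Pi$ with the geometric $H^1(C_{hg},\mu_\ell)$. The curve $C_{hg}$ is irreducible with normalization $C_{f_0}$. Hence $E^\Pi$ is an extension of $J_{f_0}[\ell]$ by a sum of lines, one for each root of even multiplicity, and $F$ permutes these lines as it permutes the roots. It follows that $|\Hom(E^\Pi,N)^F|\le a(f_0)^k\prod_{Q^2\mid g}\ell^k$.
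\end{proof}

\section{Proofs of Theorems~\ref{thm:five}, \ref{thm:all} and~\ref{thm:rho}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Consider the finite \'etale cover of $\Conf_n\A^1$ with fibre $\Sur(T_\ell J_f,H)$ over $f$. This fibre has $|\Sur(\Cl_f,H)|$ rational points. Geometrically, it is the set of generating tuples in $X^n$ with a prescribed product. For large $n$, the image of the Weil pairing identifies the geometric components of the cover with $\wedge^2H$, on which Frobenius acts by $q^{\pm1}$; see \cite{LST,Wo}. So the geometrically constant part of the permutation sheaf contributes exactly $|(\wedge^2H)[q-1]|\cdot|\cP_n|$ to the point count.

By Theorem~\ref{thm:LL}(2), the complementary summand has $H_c^{2n-i}=0$ for $i<\varepsilon n$, where $\varepsilon=1/(2I)$ and $n$ is large. Choose $s$ with $q^{-1/2}<s<1/|H|$. By Theorem~\ref{thm:KS} and Theorem~\ref{thm:tor} for $\cA(V_H)$, this summand contributes at most
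\[ \sum_{i\ge\varepsilon n}q^{n-i/2}\dim H_i(\Conf_n\C,\cL_n)\le C(n+1)^{|H|}(s\sqrt q)^{-\varepsilon n}q^n.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
Let $\kappa$ be the claimed average, and put $M_n=q^{-n}\sum_{f\in\cP_n}a(f)^k$ for odd $n$. We must show that $M_n\to\kappa(1-1/q)$.

Fix a large $r$, and let $R$ be the product of all monic irreducibles of degree $\le r$. For large $n$, choose points $x_i$ of degrees $d_i=(\ell-1)(\lfloor\sqrt n\rfloor+i)$. Then $|\Sigma|=O_r(\sqrt n)$. By Proposition~\ref{pro:sum},
\begin{equation}\label{eq:total}
\sum_{h\mid R}\ \sum_{g\in\cS(\F_q)}\theta(g)=o(q^n),
\end{equation}
uniformly in the $x_i$. Here $\cS$ and $\theta$ depend on $h$. The pairs with $g$ squarefree correspond bijectively, via $f=hg$, to the $f\in\cP_n$ prime to $P$.

Group the other pairs by the part $b=\prod Q^{m_Q}\ne1$ of $g$ formed by its repeated factors. All these $Q$ have degree $>r$. For fixed $b$, the pair $(h,g)$ is determined by $f_0$, which has degree $n-\sum2\lfloor m_Q/2\rfloor\deg Q$. By Lemma~\ref{lem:tail}, these pairs contribute at most $\epsilon(r)\,q^n\max_{n'<n}M_{n'}$, where
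\[ \epsilon(r)=C\bigg(\prod_{\deg Q>r}\Big(1+\sum_{m\ge2}C^m|Q|^{(m-2)/2-2\lfloor m/2\rfloor}\Big)-1\bigg). \]
The exponent of $|Q|$ is at most $-\max\{3,m\}/2$. Hence $\epsilon(r)\to0$ as $r\to\infty$.

Now average \eqref{eq:total} over all choices of $x_1,\dots,x_k$. These choices are independent, and only a proportion $o(1)$ of them meets the roots of a given $f$. By Lemma~\ref{lem:weil}, the average contribution of $f\in\cP_n$ is $a(f)^k-\kappa+o(1)a(f)^k$, uniformly in $f$. Therefore
\[ |M_n-\kappa(1-1/q)|\le\epsilon(r)\max_{n'<n}M_{n'}+o(1)(1+M_n) \]
for each fixed large $r$. Taking one $r$ with $\epsilon(r)<1/2$ shows that the $M_n$ are bounded. Letting $n\to\infty$ and then $r\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
By Theorem~\ref{thm:growth}, $\rho(\Z/5)=1$. So Theorem~\ref{thm:rho} applies with $\ell=5$ and $k=1$ to every $q$ prime to $10$.
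\end{proof}

In the same way, $\Avg|\Cl_f[3]|^2=5+\gcd(3,q-1)$ for every $q$ prime to $6$. Together with the case $H=\Z/3$, this is \eqref{eq:CL} for $H=(\Z/3)^2$.

\section{An example}\label{s:example}

We look more closely at $H=\Z/5$. By \cite[\S4]{HMV}, the degeneration of $V_{\Z/\ell}$ in characteristic $\ell$ comes from the diagonal braiding with $q_{11}=1$ and $q_{12}q_{21}=q_{22}=-1$. Its Cartan matrix is
\[ \begin{pmatrix}2&1-\ell\\-1&2\end{pmatrix}, \]
which is of finite type for $\ell=3$, affine for $\ell=5$, and indefinite for $\ell\ge7$. This suggests Theorem~\ref{thm:growth} but does not prove it, because a Nichols algebra can shrink under reduction.

For two strands, \eqref{eq:trace} can be checked by hand. Let $\zeta=e^{2\pi i/5}$. The $R$-matrix of $\mathfrak{sp}_4$ at $v=e^{\pi i/10}$ has eigenvalues $i\zeta^{-1}$, $i\zeta$, $i$, on summands of quantum dimensions $2$, $2$, $1$. So the right side of \eqref{eq:trace} for $c^m$ is
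\[ (-1)^m(1+2\zeta^m+2\zeta^{-m})^2. \]
This is $(-1)^m25$ if $5\mid m$, and $(-1)^m5$ otherwise. It agrees with the left side, since $B_2$ has five fixed points and four orbits of length five on $X^2$.

Finally, $\Theta=[E]-[\cT_1(\F_5)]-[\cT_1(\mu_5)]$. Near a polynomial with one double root, $\Phi$ is a line and $\Gamma$ has ten orbits on $E$. Five of them are the points of $\Phi$, and they cancel against $\cT_1(\F_5)$. The other five are distinguished by the pairing with $\Phi$, and they cancel against $\cT_1(\mu_5)$. Each of the two auxiliary sets has one rational point on average. This accounts for the value $2$ in Theorem~\ref{thm:five}.

\section{Appendix: On Hurwitz spaces of the punctured plane}

Stability results for punctured surfaces are due to Ellenberg and Landesman \cite{EL} and to Landesman and Levy \cite{LL2}. We need a range that is independent of the punctures and their labels, so we derive Proposition~\ref{pro:stable} directly from Theorem~\ref{thm:LL}. Step~4 adapts an argument of Etingof and Gra\~na \cite{EG}.

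\begin{proof}[Proof of Proposition~\ref{pro:stable}]
It is classical that for $n>2i$ the $i$-th Betti number of $\Conf_n(\C\setminus\Sigma)$ is the coefficient $\beta_i(m)$ of $s^i$ in $(1+s)/(1-s)^m$. Let $\omega_n$ be the number of braid orbits on $X^n\times\prod Y_j$. Since $\cM_n$ is semisimple, we have to show that
\begin{equation}\label{eq:goal}
\dim H_i(\Conf_n(\C\setminus\Sigma),\cM_n)\le\omega_n\beta_i(m).
\end{equation}

\emph{Step 1. It suffices to prove \eqref{eq:goal} for $n$ large in terms of $i$, $m$ and the $Y_j$.}
Join the punctures to infinity by disjoint rays, and filter by the number $p$ of points on the rays. In the resulting spectral sequence, $E^1_{p,j}$ is a sum of copies of $H_j(\Conf_{n-p}\C,\cL_{n-p})$, with an index set independent of $n$. Adding points far from the rays induces $U$ on each copy. By Theorem~\ref{thm:LL}(1), both sides of \eqref{eq:goal} are therefore periodic in $n$ for $n\ge2I(i+2)$.

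\emph{Step 2. Reduction to a combinatorial complex.}
We use induction on $m$. The case $m=0$ is Theorem~\ref{thm:LL}(2). Let $Y$ be the crossed set at the last puncture and $Y'$ the product of the others. Let $N_n$ be the span of the braid orbits on $X^n\times Y'$. Prepending $x\in X$ defines maps $\alpha(x)\colon N_n\to N_{n+1}$ with $\alpha(a)\alpha(x)=\alpha(x)\alpha(a^x)$. Put $K_p=\Q[Y\times X^p]\ot N_{n-p}$; it describes $p$ points on the last ray. Pushing the $i$-th point off to either side gives the cubical face maps
\begin{align*}
\partial_i(w,x,o;r)&=\big(w,o;\alpha(x^{|o|})r\big),\\
\partial_i'(w,x,o;r)&=\big(w^x,o;\alpha(x^{|w^x||o|})r\big),
\end{align*}
where $w\in Y\times X^{i-1}$ and $o\in X^{p-i}$. Let $d=\sum_i(-1)^i(\partial_i-\partial_i')$.

Filter by the number of points on the last ray only. By induction, for large $n$ and bounded $p$, the $j$-th row of $E^1$ is $K$ tensored with the stable $H_j$ of the configuration space with $m-1$ punctures. Since $\sum_{j\le i}\beta_j(m-1)=\beta_i(m)$, it suffices to prove $\dim H_p(K)\le\omega_n$ for large $n$.

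\emph{Step 3. Fixing the monodromy group.}
The labels of an orbit $r$ generate a subgroup $G'$ of $G$. Filtering by $|G'|$ splits $K$ into subquotients $K^{G'}$, in which $\alpha(x)=0$ for $x\notin X'=X\cap G'$. The set $X'$ is a single class of $G'$ and generates it. For $x\in X'$ we have $x^g\in X'$ if and only if $g\in G'$.

We claim that $\alpha(x)$ is bijective on the orbits with group $G'$ if $x\in X'$ and $n$ is large. Suppose that the moving labels of a tuple generate a proper subgroup $G''$ of $G'$. Take a label that occurs twice, and move one copy around the first puncture whose label is not in $G''$. This enlarges $G''$. So we may assume that the moving labels generate $G'$. By \cite[Proposition 3.4]{EVW}, they can be braided so that the first is $x$ and the others still generate $G'$. Thus $\alpha(x)$ is onto. The numbers of orbits are then non-increasing, hence eventually constant, and the claim follows.

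\emph{Step 4. For $p\ge1$ we have $\dim H_p(K^{G'})\le\dim H_{p-1}(K^{G'})$.}
Write $K$ for $K^{G'}$. For $x\in X'$ and $w\in Y\times X^p$ let
\[ h_x(w;r)=(w,x;\alpha(x)^{-1}r),\qquad \tau_x=\partial'_{p+1}h_x. \]
The map $h_x$ commutes with the first $p$ pairs of faces, and $\partial_{p+1}h_x=\mathrm{id}$. So $\tau_x$ commutes with all faces and is homotopic to the identity. It kills the basis elements with $|w|\notin G'$ and permutes the others. Let $\pi$ be the projector that kills the former and averages the latter over the finite group generated by the $\tau_x$. Then $\pi$ commutes with all faces, and $H_*(K)=H_*(\pi K)$. In particular, homology is carried by chains with $|w|\in G'$.

Let $v\in\pi K_p$, and let $v_x$ be its component with last label $x$. If $x\notin X'$, then $\partial_pv_x=0$. In that case also $\partial_p'v_x=0$, because for a term $(w,x;r)$ we have $x^{|w^x|}=x^{|w|x}$ and $|w|x\in G'$. If $x\in X'$, then $\tau_xv_x=v_x$ and $v_x=h_x\partial_pv_x$, so $\partial_p'v_x=\tau_x\partial_pv_x=\partial_pv_x$. Hence on $\pi K$ the differential agrees with the differential $d'$ that omits the last pair of faces. It follows that $H_p(K)=\pi H_p(K,d')$.

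In positive degrees, $(K,d')$ is a direct sum over the last label $x$. The summand for $x$ is a shifted complex of the same kind as $K$, with $\alpha(a)$ replaced by $\alpha(a^x)$. Its homology is therefore carried by terms $(w,x;r)$ with $|w|\in xG'x^{-1}$. Such a term is killed by $\pi$ unless $|w|x\in G'$, that is, unless $x\in X'$. The $\tau_a$ permute the summands with $x\in X'$ transitively, so an invariant class is determined by one component. Finally, $h_x$ identifies that summand with $K$ shifted by one. This proves the inequality.

\emph{Step 5. We have $\sum_{G'}\dim H_0(K^{G'})\le\omega_n$.}
The space $H_0(K^{G'})$ is spanned by the pairs $(y;r)$ with $|y|\in G'$. Each pair determines a braid orbit with group $G'$. Suppose that two pairs determine the same orbit. Then they are linked by a chain of identifications $\partial_1(y,x;r)\sim\partial_1'(y,x;r)$ in the unfiltered complex, with all labels in $G'$. Apply $z=\prod_{x\in X'}\alpha(x)^2$, which commutes with every $\alpha(a)$. The whole chain then lies in $K^{G'}$. By Step~3, $z$ is bijective there, so the two pairs were already equal in $H_0(K^{G'})$.

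Steps 4 and 5 give the bound required in Step~2.
\end{proof}

Two problems are left open by our method.

\begin{question}
What is $\rho(\Z/\ell)$ for $\ell\ge7$? Any upper bound below $\ell$ lowers the threshold in Theorem~\ref{thm:rho}.
\end{question}

\begin{question}
For $H=\Z/5$, does the trace function of $\IC([E])$ count algebraic structures that also make sense over $\Z$, as cubic rings do for $H=\Z/3$?
\end{question}

\end{document}
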